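\documentclass[reqno,english]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\sC}{\mathsf C}
\newcommand{\p}{{\bf p}}
\newcommand{\m}{{\bf m}}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\mot}{mot}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\inn}{in}
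\newcommand{\Err}{\mathrm{Err}}

\begin{document}

\title[A discontinuous rigidity transition]{A discontinuous transition for rigidity percolation in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study generic rigidity in $\R^d$ of bond percolation on a spread-out $D$-dimensional lattice. For all $d,D\ge3$ and every sufficiently large fixed lattice degree, we prove that the rigidity transition is discontinuous: below the critical point there is no infinite rigid cluster, and above it the density of such clusters is bounded away from zero. As the lattice degree grows, the critical point converges to the $d$-orientability threshold of the Erd\H{o}s--R\'enyi graph.
\end{abstract}
\maketitle

\section{Introduction}

Let $G=(V,E)$ be a locally finite graph, and fix an embedding $\p:V\to\R^d$ with algebraically independent coordinates. A \emph{motion} of $G$ is a map $\m:V\to\R^d$ that satisfies
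\begin{equation}\label{eq:motion}
\langle \m(u)-\m(v),\p(u)-\p(v)\rangle=0
\end{equation}
for every edge $uv$. The matrix of this linear system is the \emph{rigidity matrix}. A finitely supported dependency among its rows is a \emph{stress}, and a minimal dependent set of edges is a \emph{circuit}. Two vertices $u,v$ are \emph{linked} if \eqref{eq:motion} follows from the equations of finitely many edges. The linked pairs form the \emph{closure} $\sC_d(G)$, and a \emph{rigid cluster} is a maximal clique of $\sC_d(G)$. These notions do not depend on $\p$, and for $d=1$ the rigid clusters are the connected components. See \cite{GSS} for background.

Rigidity percolation asks how large rigid clusters emerge when edges are added at random. In the random graph $\cG(n,p)$, Lew, Nevo, Peled and Raz \cite{LNPR} determined when the whole graph becomes rigid. They conjectured that a giant rigid component appears abruptly at $p=c_d/n$, where the average degree of the $(d+1)$-core reaches $2d$. The constant $c_d$ is the $d$-orientability threshold \cite{CSW,FR}; for example, $c_3\approx5.7549$. The case $d=2$ was known from \cite{KMT}. Krivelevich, Lew and Michaeli \cite{KLM} found a giant rigid component at large constant average degree, and Peled \cite{Peled} proved that a linear-size clique appears in the closure exactly at $c_d$. The transition on trees is also of first order \cite{MDL}.

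The question that motivates the subject in physics is whether this jump survives in a finite-dimensional material. Simulations suggest that it does not on the triangular lattice \cite{JT}, and that it does on the face-centred cubic lattice in $\R^3$ \cite{CT}. Holroyd \cite{Hol98,Hol01} laid the rigorous foundations of the lattice model and showed that its critical probability is nontrivial on a broad class of lattices. To our knowledge, discontinuity at a nontrivial critical point has not been proved for Bernoulli percolation on any finite-dimensional lattice. Results on $\cG(n,p)$ do not decide the matter. On a lattice, rigid and flexible regions can lie side by side, and random fluctuations of the edge density may smooth out the jump. In two dimensions they are known to do so for a wide class of spin systems \cite{IM,AW}.

In this paper we prove that the jump survives in every dimension from three on, for spread-out lattices. Consider the periodic graph on $\Z^D\times[N]$ in which distinct vertices $(x,i)$ and $(y,j)$ are adjacent if $\|x-y\|_\infty\le1$. One may picture $N$ joints in each unit cube of $\R^D$, with bars allowed between joints in equal or touching cubes. Let $G$ be the random subgraph that keeps each edge independently with probability $c/(3^DN)$. Let $\theta(c)$ be the probability that a given vertex belongs to an infinite rigid cluster of $G$ in $\R^d$. The physical case is $d=D=3$.

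\begin{theorem}\label{thm:main}
For all $d,D\ge3$ there exist $\theta_0>0$ and $N_0$ such that for every $N\ge N_0$ there is $c_*=c_*(N)$ with the following properties.
\begin{enumerate}[(i)]
\item If $c<c_*$, then almost surely $G$ has no infinite rigid cluster.
\item If $c>c_*$, then $\theta(c)\ge\theta_0$.
\end{enumerate}
Moreover, $c_*(N)\to c_d$ as $N\to\infty$.
\end{theorem}

\begin{remark}
The theorem concerns a fixed $N$: the function $\theta$ has a true discontinuity, and not just a steep rise that sharpens as $N\to\infty$. For $d\ge3$ a rigid cluster need not induce a rigid subgraph. We count clusters, as do \cite{CT,Peled}, whereas \cite{LNPR,Hol98} count rigid subgraphs. Part (i) excludes infinite objects of both kinds.
\end{remark}

The proof is a Peierls argument. As in the work of Lebowitz, Mazel and Presutti \cite{LMP} on long-range particle systems, a mean-field computation shows that an interface between the two phases has a positive cost. Here the cost is a gain in the rank of the rigidity matrix. One must then show that random fluctuations cannot pay for it. For the random-field Ising model this was done in \cite{Imbrie,BK,DZ}, where the two phases are related by a symmetry. We have no such symmetry, and use the submodularity of the rank instead. No combinatorial characterization of rigidity is needed. Other borrowed ideas are credited where they appear.

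Outline: In Section~\ref{sec:main} we derive Theorem~\ref{thm:main} from three propositions. Section~\ref{sec:reg} collects the mean-field estimates. Section~\ref{sec:pure} describes the two pure phases, and Section~\ref{sec:cost} bounds the cost of an interface. We end in Section~\ref{sec:open} with open problems.

\section{Proof of the main Theorem~\ref{thm:main}}\label{sec:main}

A \emph{cell} is a point $x\in\Z^D$, identified with its $N$ vertices. Distances between cells are in the $\ell^\infty$ norm, cells at distance $1$ are adjacent, and $B_s(x)$ is the ball of radius $s$. For a set $\Lambda$ of cells, $\partial\Lambda$ is the set of cells outside $\Lambda$ that are adjacent to it. The \emph{volume} $\vol(A)$ of a vertex set is the sum of its degrees in $G$. We write $C$ and $\alpha$ for large and small positive constants that do not depend on $N$. Throughout, $|c-c_d|\le\delta_0$ for a sufficiently small $\delta_0$, and $N$ is large.

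We use the following standard facts. Circuits are $2$-connected and have minimum degree at least $d+1$. Two cliques of the closure with $d$ common vertices lie in one clique. Finally, the $1$-extension theorem \cite{TW} has the following well-known consequence.

\begin{observation}\label{obs:ext}
If $z$ has exactly $d+1$ neighbors in a circuit $Z$, then these neighbors are pairwise linked in $Z-z$.
\end{observation}

Let $H$ be obtained from $G$ by $t$ rounds of deleting all vertices of degree at most $d$, where $t$ is a large constant. Every circuit of $G$ lies in $H$.

We detect the phase of a cell through vertices of degree $d+1$. Fix a small constant $\delta>0$, call $(x,i)$ \emph{reserved} if $i\le\delta N$, and let $G^\circ$ be the graph induced on the other vertices. A \emph{probe} is a reserved vertex $z$ of degree $d+1$ such that
\begin{itemize}
\item each neighbor of $z$ is the root of a complete $d$-ary tree of depth $t$ in $G^\circ$, and
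\item exactly two neighbors $(y,j)$ of $z$ have $j$ odd.
\end{itemize}
Probes are pairwise nonadjacent, and a probe and its neighbor set $N(z)$ lie in $H$. The two odd neighbors form the \emph{head} of $z$, and the others form its \emph{tail}. Order both lexicographically, and let $a(z)$ and $b(z)$ be their first vertices. To \emph{split} $z$ is to delete it, join its head by an edge, and join its tail by a path. The $d-1\ge2$ new edges cover $N(z)$.

We work in one of two settings. In the first, the \emph{active} circuits are the circuits of $G$. In the second, we fix a distant linked pair $u,v$, and one circuit of $G+uv$ through $uv$ is active as well. An edge is \emph{stressed}, and a probe is \emph{marked}, if it lies in an active circuit. A cell is \emph{positive} if at most $\epsilon N$ of its probes are unmarked, and \emph{negative} if at most $\epsilon N$ are marked. Let $\sigma$ be the indicator function of the positive cells.

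In Section~\ref{sec:pure} we fix $\epsilon$ and define \emph{good} cells. Whether a cell is good depends only on $G$ within a bounded distance, and it is good with probability $1-O(1/N)$. No cell in or next to a good cell is both positive and negative. In the second setting we also declare the cells within distance $t+2$ of $u$ or $v$ to be not good.

A cell $x$ is \emph{singular} if it is not good, or if $B_1(x)$ is neither entirely positive nor entirely negative. Put $\rho=\lceil\log^2N\rceil$. A \emph{contour} is a connected component of the set of cells within distance $\rho$ of a singular cell. Its \emph{hull} is the smallest axis-parallel box that contains it.

\begin{proposition}(Pure phases)\label{prop:pure}
There is a constant $\nu>0$ such that the following hold for cells that lie in no contour.
\begin{enumerate}[(i)]
\item No stressed edge meets a negative cell.
\item In the first setting, each positive cell $x$ has a clique $K_x\subseteq B_1(x)$ of $\sC_d(G)$ with $|K_x|\ge\nu N/2$, and $|K_x\cap K_y|\ge d$ for adjacent positive cells $x,y$.
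\end{enumerate}
\end{proposition}

A \emph{system} is a pair $(\Gamma,\sigma')$, where $\Gamma$ is a union of contours and $\sigma':\Z^D\to\{0,1\}$. We require that $\sigma'=\sigma$ on $\Gamma$, and that $\sigma'(x)=\sigma'(y)$ for adjacent cells $x,y$ that are not both in $\Gamma$. Put $\gamma=1/(100D)$.

\begin{proposition}(Cost of contours)\label{prop:cost}
There are a constant $\tau>0$ and a stationary field $Y(x)\ge0$, determined by $G$, with $\|Y(0)\|_2\le CN$ and the following properties.
\begin{enumerate}[(i)]
\item Call a finite connected set $K$ of cells \emph{heavy} if $\sum_KY\ge N^{1-\gamma}|K|$. The probability that $0$ lies in a heavy set of at least $n$ cells is at most $CN^{-1/2}n^{-10D}$.
\item If $(\Gamma,\sigma')$ is a system in which $\Gamma$ and $\{\sigma'=1\}$ are finite, then
\[\tau N\rho^{-D}|\Gamma|\le\textstyle\sum_\Gamma Y+O_N(1),\]
where the last term does not depend on $u,v$.
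\item If $(\Gamma,\sigma')$ is a stationary system in the first setting, then
\[\tau N\rho^{-D}\,\P(0\in\Gamma)\le\E[Y(0);\,0\in\Gamma].\]
\end{enumerate}
\end{proposition}

Write $\str$ for the dimension of the space of stresses. Let $s_N(c)$ be the limit of $\E\str(G[\Omega])/(N|\Omega|)$ over large boxes $\Omega$, which exists by superadditivity.

\begin{proposition}(Density of stresses)\label{prop:dens}
As $N\to\infty$ we have $s_N(c_d)\to0$, and $\liminf s_N(c)>0$ for every fixed $c>c_d$.
\end{proposition}

The next observation lets us treat contours one at a time.

\begin{observation}\label{obs:erase}
Suppose that $\chi:\Z^D\to\Z$ takes equal values on any two adjacent cells that lie in no contour, and let $K$ be a finite contour. Then there is a function $\chi_K$, vanishing outside the hull of $K$, such that for adjacent $x,y$ the difference $\chi_K(x)-\chi_K(y)$ equals $\chi(x)-\chi(y)$ if $x$ or $y$ is in $K$, and is $0$ otherwise.
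\end{observation}

Indeed, three mutually adjacent cells meet at most one contour, so the prescribed differences sum to zero around every triangle. Triangles generate all cycles of the adjacency graph, and the complement of the hull is connected.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin in the first setting. Fix $n\ge1$, let $\Gamma$ be the union of the contours of diameter at least $n$, and put $\sigma'=\sigma-\sum_K\sigma_K$, where $K$ runs over the other contours. Each $\sigma_K$ is constant on every contour of $\Gamma$. This constant is $0$, since such a contour does not fit into the hull of $K$. Hence $(\Gamma,\sigma')$ is a stationary system. (If $\Gamma$ is empty, take $\sigma'=0$.)

Sum $Y$ over the components of $\Gamma\cap\Omega$ for a large box $\Omega$, separating the heavy components from the rest. By Proposition~\ref{prop:cost}(i) and Cauchy--Schwarz,
\[
\E[Y(0);\,0\in\Gamma]\le N^{1-\gamma}\,\P(0\in\Gamma)+CN^{3/4}n^{-5D}.
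\]
Part (iii) now gives $\P(0\in\Gamma)\le N^{-1/5}n^{-5D}$. Thus almost surely all contours are finite and every cell lies in finitely many hulls. Moreover, a given cell lies in no hull with probability $1-o(1)$ as $N\to\infty$.

Let $\chi$ be the indicator of a component of the complement of the contours. Since $\chi-\sum_K\chi_K$ is constant, all cells that lie in no hull belong to one such component. We call it the \emph{sea}. It is infinite, and it is entirely positive or entirely negative. By ergodicity, its sign depends only on $c$.

If the sea is positive, the cliques $K_x$ of its cells lie in one infinite rigid cluster. Therefore $\theta(c)\ge\theta_0$ for a constant $\theta_0>0$.

Suppose that the sea is negative and that $u$ lies in an infinite rigid cluster. Choose $v$ in this cluster far from $u$, and pass to the second setting. Only finitely many cells change their status, so we again have a negative sea $S$ and finite contours. By Proposition~\ref{prop:pure}(i), the circuit through $uv$ yields a path of cells from $u$ to $v$ that avoids $S$.

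Write $\chi=1-\mathbf 1_S=\sum_K\chi_K$. Each $\chi_K$ changes only between a cell of $K$ and a cell of $S$, so it is constant along this path. Some $\chi_K$ is therefore nonzero at both $u$ and $v$. This contour $K$ is adjacent to $S$, and its hull contains $u$ and $v$. As $\sigma_K=\sigma=0$ on $S$, the pair $(K,\sigma_K)$ is a system. By Proposition~\ref{prop:cost}(ii), $K$ is heavy once $v$ is far enough. However, by part (i) and the Borel--Cantelli lemma, only finitely many heavy sets have a hull containing $u$. This contradiction shows that there is no infinite rigid cluster.

We have shown that for each $c\in[c_d-\delta_0,c_d+\delta_0]$, either $\theta(c)=0$ or $\theta(c)\ge\theta_0$. It remains to examine the endpoints. A negative sea implies $s_N(c)=o(1)$, so by Proposition~\ref{prop:dens} the sea is positive at $c_d+\delta_0$.

Suppose that it is also positive at $c_d-\delta_0$. Then at least $\alpha N^2$ lattice edges per cell, on average, are linked. Raising $c$ to $c_d$ adds on average at least $\alpha\delta_0N$ of them per cell, and each creates a new independent stress. The dimension of the stresses restricted to a box $\Omega$ exceeds $\str(G[\Omega])$ by at most the number of edges leaving $\Omega$. Hence $s_N(c_d)\ge\alpha\delta_0$, contradicting Proposition~\ref{prop:dens}.

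Since $\theta$ is nondecreasing and $\delta_0$ is arbitrarily small, the theorem follows.
\end{proof}

\section{Mean-field estimates}\label{sec:reg}

We use two small parameters $\beta$ and $\kappa$. The constants are chosen in the order $\beta,\kappa,t,\delta_0,N$, each sufficiently small or large in terms of the previous ones. The letter $\eta$ denotes a quantity that is $O(\kappa^A)$ for every $A$, and may change from line to line. In Sections~\ref{sec:reg} and~\ref{sec:pure}, the constants $C$ and $\alpha$ do not depend on $\kappa$.

As $N\to\infty$, neighborhoods in $G$ converge to the Poisson Galton--Watson tree, just as in $\cG(n,c/n)$. Suppose that $X$ depends on the edges in $m$ cells, and that resampling the edges at one vertex changes $X$ by an amount with bounded moments. Burkholder's inequality then gives
\begin{equation}\label{eq:conc}
\|X-\E X\|_p\le C_p\sqrt{Nm}\qquad(p\ge2).
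\end{equation}
In particular, local counts in a cell are close to their means with probability $1-O(1/N)$.

Put $\psi(\lambda)=\E(\Poi(\lambda)-d)_+$ and $\Psi(\lambda)=\psi'(\lambda)=\P(\Poi(\lambda)\ge d)$, and define
\[
\Theta(c,h,a)=\psi(h+ca)-ca^2/2 .
\]
Let $\phi(c)$ be the largest solution of $a=\Psi(ca)$, and write $\phi=\phi(c_d)$. The fraction of vertices that are roots of $d$-ary trees of depth $\ell$ tends to $\phi(c)$ as $\ell\to\infty$.

We recall the structure of the $(d+1)$-core of $\cG(n,c/n)$ above its threshold \cite{PSW,CW,JL}. It has $(\P(\Poi(\lambda)=k)+o(1))n$ vertices of each degree $k\ge d+1$, where $\lambda=c\phi(c)$, and it is uniformly distributed given its degrees. Hence its number of edges minus $d$ times its number of vertices is $(\Theta(c,0,\phi(c))+o(1))n$, and $\Theta(c_d,0,\phi)=0$. As $t\to\infty$, the graph left after $t$ rounds of deletion differs from the core in a vanishing fraction of vertices and edges.

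The function $\Psi$ is first convex and then strictly concave, and $\partial_a\Theta=c(\Psi(h+ca)-a)$. It follows that $\Theta(c_d,0,\cdot)$ is maximized exactly at $0$ and $\phi$, that $\phi(c)$ is continuous near $c_d$, that $\Theta(c,0,\phi(c))>0$ for $c>c_d$, and that
\begin{equation}\label{eq:stable}
c_d\Psi'(c_d\phi)<1 .
\end{equation}

For a vertex set $A$ of $H$, or of the core, $e(A)$ and $\cut(A)$ count the edges of that graph with two endpoints and with exactly one endpoint in $A$.

\begin{lemma}\label{lem:exp}
For every $\beta>0$ there are $k$ and $\beta'>0$ such that the following holds with probability $1-O(1/N)$. If both $A$ and $V(H)\setminus A$ have at least $\beta N$ vertices in $B_2(x)$, then at least $\beta'N$ edges of $H$ in $B_k(x)$ join them. The same holds in $\cG(n,c/n)$, viewed as a single cell.
\end{lemma}
\begin{proof}
Write $G=G_1\cup G_2$ with independent parts, where $G_2$ has small expected degree. Let $H_1\subseteq H$ be defined from $G_1$. By the continuity of $\phi(c)$, we may assume that $H\setminus H_1$ has at most $\beta N/4$ vertices in $B_2(x)$.

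Make each vertex a \emph{center} with probability $2^{-\ell}$. For large $t$, almost every vertex of $H_1$ has at least $3^\ell$ vertices within distance $\ell$ in $H_1$. So for large $\ell$, all but $\beta N/4$ vertices of $H_1$ in $B_2(x)$ can be assigned a center within this distance. At most $2^{1-\ell}(2\ell+5)^DN$ centers are used.

A two-coloring of the centers colors the assigned vertices. If each color then occurs $\beta N/4$ times, two equal or adjacent cells contain $\alpha N$ vertices of opposite colors. Hence $G_2$ has $\alpha N$ bichromatic edges, except with probability $e^{-\alpha N}$. Here $\alpha$ does not depend on $\ell$, so for large $\ell$ this holds for all colorings at once.

Now color the centers according to $A$, and suppose that fewer than $\beta'N$ edges in $B_{\ell+2}(x)$ are cut. A vertex whose color disagrees with $A$ is within distance $\ell$ of such an edge. By Cauchy--Schwarz, these vertices have total volume $O_\ell(\sqrt{\beta'}N)$. For small $\beta'$, most bichromatic edges are therefore cut, a contradiction.
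\end{proof}

The next lemma says that the critical core is orientable with room to spare.

\begin{lemma}\label{lem:slack}
Asymptotically almost surely (a.a.s.), every vertex set $A$ of the $(d+1)$-core of $\cG(n,c_d/n)$ satisfies $d|A|-e(A)\ge\kappa\cut(A)-\eta n$.
\end{lemma}
\begin{proof}
Let $Q$ be the complement of $A$ in the core. We distinguish three cases, using a small constant $\epsilon_0$.

\emph{Small $A$.} If $|A|\le\epsilon_0n$, a first moment bound gives $e(A)\le2|A|$. Vertices of degree above $1/\kappa$ have total volume at most $\eta n$, so $d|A|-e(A)\ge|A|\ge\kappa\cut(A)-\eta n$.

\emph{Small $Q$.} Let $k_v$ be the core degrees and $m$ their sum, and suppose that $\sum_Qk_v\le\epsilon_0m$. Put $w(Q)=\sum_Q(k_v-d-1)$. Call $v$ \emph{bare} if $k_v=d+1$. In the configuration model, the bare vertices span a branching process of mean $c_d\Psi'(c_d\phi)<1$. Hence there are $y>0$ and $\vartheta<1$ with
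\[
\sum_vy^{k_v-d-1}\sum_{l\ge2}\binom{k_v}{l}y^{l-2}\le\vartheta m/2 .
\]
Consider subgraphs of minimum degree at least $2$ with $j$ vertices, $i$ edges and $w\le2(i-j)$. Their expected number is at most
\[
y^{-4(i-j)}\frac{(\vartheta m/2)^j}{j!}\,\frac{(2i-1)!!}{(m-2i)^i}
\le2\vartheta^j\Big(\frac{2i}{y^4m}\Big)^{i-j}\Big(1-\frac{2i}m\Big)^{-i}.
\]
This is exponentially small in $i$ when $2i\le\epsilon_0m$, so a.a.s.\ there is no such subgraph with $i\ge\sqrt n$. Applying this to the $2$-core of $Q$ gives $e(Q)-|Q|\le w(Q)/2-T+\sqrt n$, where $T$ is the number of tree components of $Q$. Since the whole core has average degree $2d+o(1)$,
\[
d|A|-e(A)=w(Q)+|Q|-e(Q)+o(n)\ge w(Q)/2+T-o(n).
\]

The vertices of $Q$ that are not bare have total degree at most $(d+2)w(Q)$. Thus the bare part of $Q$ has at most $T+(d+2)w(Q)$ tree components. All but $Ce^{-\alpha\ell}n$ bare vertices of the core lie in components of its bare part that are trees of size at most $\ell$. Therefore $\cut(A)\le C\ell(w(Q)+T)+Ce^{-\alpha\ell}n$. Take $\ell$ to be a small multiple of $1/\kappa$.

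\emph{The remaining sets.} By Lemma~\ref{lem:exp}, these satisfy $\cut(A)\ge\beta'n$ for a constant $\beta'>0$. We compare with a model that has loops. Take $\Poi(cn/2)$ independent uniform ordered pairs as edges, and $\Poi(hn)$ uniform loops. Let $X$ be the maximum, over vertex sets $A'$, of the number of edges and loops inside $A'$ minus $d|A'|$. This variable is concentrated. We claim that $F(c,h)=\E X/n$ satisfies
\begin{equation}\label{eq:formula}
F(c,h)\le\max_{0\le a\le1}\Theta(c,h,a)+o(1).
\end{equation}

We use adaptive interpolation \cite{BM}. The maximizers $A'$ are closed under union. Let $an$ be the size of the largest one, and put $b(c,h)=\E a$. Then $\partial_hF=b$ and $\partial_cF=\E a^2/2$, and $b$ increases with $h$. Adding $\Poi(\zeta n)$ loops raises $X$ by at least $(a\zeta-o(1))n$, while the expected rise is at most $\zeta b(c,h+\zeta)n$. By concentration, $\E a^2\le b(c,h+\zeta)^2+o(1)$.

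Let $h_s$ solve $\dot h_s=b(c-s,h_s)$ for $0\le s\le c$, starting from $h_0\in[h,h+\sqrt\zeta]$. Then
\[
\frac{d}{ds}F(c-s,h_s)\ge\frac{b(c-s,h_s)^2}2-\frac{b(c-s,h_s+\zeta)^2-b(c-s,h_s)^2}2-o(1).
\]
The map $h_0\mapsto h_s$ has derivative at least $1$, so the average of the second fraction over $h_0$ is at most $\sqrt\zeta$. Integrate over $s$, and use $F(0,h)=\psi(h)$ and Jensen's inequality. For some $h_0$ we obtain $F(c,h_0)\le\Theta(c,h_0,\bar b)+c\sqrt\zeta+o(1)$, where $\bar b$ is the time average of $b$. Letting $\zeta\to0$ proves \eqref{eq:formula}.

Now start from the graph with $c=c_d$ and no loops. Delete each edge with probability $s/c_d$. For each deleted pair $(v,w)$, put a loop at $v$ if $w$ is the root of a $d$-ary tree of depth $\ell$ in the remaining graph. Given that graph, the loops are Poisson and uniform. Their rate is a.a.s.\ at most $h=s\phi'/2$, where $\phi'\downarrow\phi$ as $\ell\to\infty$. The derivatives $(\partial_c\Theta,\partial_h\Theta)$ equal $(0,0)$ and $(\phi^2/2,\phi)$ at the two maximizers of $\Theta(c_d,0,\cdot)$. Hence \eqref{eq:formula} gives
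\[
X/n\le s(\phi'-\phi)+o(s)
\]
with high probability and in conditional expectation given the original graph.

On the other hand, if $vw$ is a core edge with a tree-like neighborhood, then $w$ is the root of such a tree avoiding $vw$. This tree survives with probability $1-O_\ell(s)$. Evaluating at $A'=A$, the conditional expectation of $X$ is at least
\[
\Big(1-\frac s{c_d}\Big)e(A)-d|A|+\frac s{2c_d}\big(2e(A)+\cut(A)\big)-O_\ell(s^2)n-o(n).
\]
Choose $\ell$ large and then $s$ small in terms of $\beta'$. We obtain $d|A|-e(A)\ge s\cut(A)/(4c_d)$, which suffices for small $\kappa$.
\end{proof}

\begin{lemma}\label{lem:flow}
There is a rule that divides each edge of $H$ between its endpoints, giving each a share in $[\kappa,1-\kappa]$, with the following properties. The shares depend only on a bounded neighborhood of the edge in $G$. If $\inn(v)$ is the total share of $v$, then in every cell $x$ we have $\E\sum_{v\in x\cap H}|\inn(v)-d|\le\eta N$.
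\end{lemma}
\begin{proof}
By Lemma~\ref{lem:slack} and the max-flow min-cut theorem, the core of $\cG(n,c_d/n)$ a.a.s.\ has such a division with $\sum(\inn(v)-d)_+\le\eta n$. Its average degree is $2d+o(1)$, so also $\sum|\inn(v)-d|\le\eta n$. For large $t$ the same holds for the graph left after $t$ rounds.

Divide the edges at vertices of degree above $1/\kappa$ equally, and set them aside. On the rest, minimize $\sum(\inn(v)-d)^2$ by projected gradient descent from the equal division. The minimum is at most $\eta n$, and after $j$ steps we are within $O_\kappa(n/j)$ of it. For fixed large $j$ this is a local rule, and by Cauchy--Schwarz its total error is at most $\eta n$. The expected error of a local rule depends asymptotically only on the local limit, and it is continuous in $c$.
\end{proof}

We record that every finite $A\subseteq V(H)$ satisfies
\begin{align}
e(A)-d|A|&\le\textstyle\sum_{A}(\inn(v)-d)-\kappa\cut(A),\label{eq:flowA}\\
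d|A|-e(A)-\cut(A)&\le\textstyle\sum_{A}(d-\inn(v))-\kappa\cut(A).\label{eq:flowQ}
\end{align}

Fix $r_0$ with $1.2^{r_0}\ge2(2r_0+1)^D$ and $(1+1/(2r_0))^D\le1.3$. Let $k\ge r_0$ be as in Lemma~\ref{lem:exp}, and let $g$ be a large constant depending on $\kappa$. We call a cell $x$ \emph{regular} if the following hold.
\begin{enumerate}[(R1)]
\item In each cell of $B_k(x)$, these quantities are at most $\eta N$: the sum of $|\inn(v)-d|$; the number of vertices of degree at most $d$ in $H$; and the volume of the vertices within distance $3$ of a cycle of length at most $g$ or of a vertex of degree above $1/\kappa$. For each $0\le j\le1/\kappa$, the vertices of degree above $j$ have volume at most $C2^{-j}N$.
\item For any equal or adjacent cells $y,y'\in B_k(x)$, at least $\nu N$ vertices have the form $a(z)=a(z')$ with probes $z\in y$ and $z'\in y'$.
\item Every set $A\subseteq B_{r_0}(x)$ with at most $\epsilon_1N$ vertices in each cell spans at most $1.1|A|$ edges of $G$.
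\item The conclusion of Lemma~\ref{lem:exp} holds at $x$.
\end{enumerate}
For suitable $\nu,\epsilon_1>0$, depending only on $d$ and $D$, a cell is regular with probability $1-O(1/N)$. Indeed, (R1) and (R2) are local counts, and (R3) is a first moment bound. For (R2) we take $\delta$ so small that $\phi((1-\delta)c)$ is bounded away from $0$.

\begin{lemma}\label{lem:linear}
Suppose that $A\subseteq V(H)$ lies in $B_j(x)$ and that all cells of $B_{j+k}(x)$ are regular. Let $P$ contain at least half of the probes of each cell of $B_j(x)$. Then
\[
\cut(A)+|\{z\in P:N(z)\subseteq A\}|\ge\alpha|A|-\eta N|B_j(x)|.
\]
\end{lemma}
\begin{proof}
Call a cell $y$ \emph{dense} if it contains more than $\epsilon_1N$ vertices of $A$. By (R4), either $\beta'N$ edges near such a cell are cut, or $A$ misses fewer than $\beta N$ vertices of $H$ in $B_2(y)$. In the latter case, for small $\beta$, (R1) and (R2) give $\nu N/4$ probes $z\in P\cap y$ with $N(z)\subseteq A$. So the left side is at least $\alpha N$ times the number of dense cells.

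Let $A'$ be the part of $A$ in the other cells. Averaging (R3) over $x$ gives $e(A')\le1.5|A'|$. Almost all degrees in $H$ are at least $4$, so $\cut(A')\ge|A'|-\eta N|B_j(x)|$. Finally, $\cut(A')$ exceeds $\cut(A)$ by at most $CN$ per dense cell.
\end{proof}

\begin{lemma}\label{lem:decay}
Suppose that each cell of $B_\ell(x)$ is regular and contains at most $\epsilon_1N$ vertices of $A$. Suppose that each vertex of $A$ in $B_{\ell-1}(x)$ has at least $4$ neighbors in $A$, apart from an independent set of vertices that have at least $2$. Then $|A\cap x|\le2^{-\lfloor\ell/r_0\rfloor}N$.
\end{lemma}
\begin{proof}
Let $B_{r_0}(y)\subseteq B_\ell(x)$ and $j<r_0$. If $A\cap B_j(y)$ has $n_1$ exceptional and $n_2$ other vertices, it meets at least $\max(n_1+2n_2,2n_1)\ge\frac43(n_1+n_2)$ edges inside $A$. By (R3), $|A\cap B_{j+1}(y)|\ge1.2|A\cap B_j(y)|$. So $|A\cap y|$ is at most half the maximum of $|A\cap y'|$ over $y'\in B_{r_0}(y)$. Iterate.
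\end{proof}

\section{Proof of Propositions~\ref{prop:pure} and~\ref{prop:dens}}\label{sec:pure}

Let $J$ be a finite graph in which some vertices are \emph{pinned}. We delete the columns of the pinned vertices from the rigidity matrix and discard the edges with two pinned ends. Let $\mot(J)$ and $\str(J)$ be the dimensions of the right and left kernels. For sets $Q,A$ of unpinned vertices, put
\begin{align*}
\df(Q)&=d|Q|-|\{\text{edges meeting }Q\}|,\\
\ex(A)&=|\{\text{edges whose unpinned ends all lie in }A\}|-d|A| .
\end{align*}
Counting equations and taking complements, we see that
\[
\mot(J)-\max\df=\str(J)-\max\ex\ge0 .
\]
The next lemma shows that on tree-like graphs this gap is small. Peled \cite{Peled} proved results of this type for random and for regular graphs. Our proof combines the random signs of Godsil and Gutman \cite{GG} with L\"uck's bound on small eigenvalues \cite{Luck}.

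\begin{lemma}\label{lem:tree}
For all $\Delta$ and $\zeta>0$ there is $g$ with the following property. If $J$ has maximum degree at most $\Delta$, and its $n$ unpinned vertices induce a graph of girth above $g/2$, then $\str(J)\le\max\ex+\zeta n$.
\end{lemma}
\begin{proof}
By Hall's theorem we can delete $\max\ex$ edges and orient the rest toward unpinned vertices, with in-degrees at most $d$. It suffices to find one embedding for which the matrix $R$ of the remaining edges has at most $\zeta n$ independent stresses. Use $\Delta^2+1$ fixed points in general position, so that vertices at distance at most $2$ receive different points.

Let $\tilde R$ be obtained by multiplying each block of $R$, indexed by an edge and an endpoint, by an independent random sign. Expand $\det(\tilde R\tilde R^T)$ by the Cauchy--Binet formula, and expand each minor according to the endpoint used by each row. Different orientations give orthogonal sign monomials. So the expected determinant is at least the contribution of our orientation. This is a product of nonzero Gram determinants from a finite list, and is at least $L^{-n}$ for some $L=L(\Delta)$.

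Fix signs that attain this bound. Enlarging $L$, we may assume that all eigenvalues of $\tilde R\tilde R^T$ and $RR^T$ are at most $L$. Then $\tilde R\tilde R^T$ has $O_\Delta(n/\log(1/y))$ eigenvalues below any small $y>0$. For $j\le g/2$, the matrices $(RR^T)^j$ and $(\tilde R\tilde R^T)^j$ have equal traces, because a closed walk in a tree uses each incidence an even number of times. Hence
\[
\dim\ker RR^T\le\operatorname{tr}(I-\tilde R\tilde R^T/L)^j\le O_\Delta(n/\log(1/y))+dn(1-y/L)^j .
\]
Choose $y$ small and then $j$ large.
\end{proof}

We apply the lemma with $\Delta=2/\kappa$ and $\zeta=e^{-1/\kappa}$. Let $J$ be obtained from a finite subgraph of $H$ by splitting probes and pinning vertices. We also allow pinned twins of vertices whose neighborhoods are disjoint. Splitting stars in a forest leaves a forest. So the lemma applies once we delete the edges coming from high degrees, short cycles and cells that are not regular. By (R1),
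\begin{equation}\label{eq:tree}
0\le\mot(J)-\max\df=\str(J)-\max\ex\le\sum_x\mathrm{err}(x),
\end{equation}
where $x$ runs over the cells that meet $J$. Here $\mathrm{err}(x)=\eta N$ if $x$ is regular, and $\mathrm{err}(x)=C(N+\vol(x))$ otherwise.

\begin{proof}[Proof of Proposition~\ref{prop:dens}]
By \eqref{eq:tree}, \eqref{eq:flowA} and Lemma~\ref{lem:flow}, we have $s_N(c_d)\le\eta+o(1)$, and $\kappa$ is arbitrary. For $c>c_d$, use $\str(G[\Omega])\ge e(A)-d|A|$ with $A=V(H)\cap\Omega$, and let $t\to\infty$. This gives $\liminf s_N(c)\ge\Theta(c,0,\phi(c))>0$.
\end{proof}

From now on $r=\lceil\kappa^{-3}\rceil$. Since $r$ is polynomial in $1/\kappa$, powers of $r$ are absorbed into $\eta$.

\begin{lemma}\label{lem:plus}
Suppose that all cells of $B_r(x)$ are regular, and let $P$ contain at least half of the probes of each of them. Let $J$ be obtained from $H[B_r(x)]$ by splitting the probes of $P$ in $B_{r-1}(x)$. Then the motions of $J$, restricted to $B_1(x)$, form a space of dimension at most $\eta N$.
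\end{lemma}
\begin{proof}
Let $Q$ maximize $\df$ in $J$. Put $Q_j=Q\cap B_j(x)$ and $y_j=|Q_j|$. For $j\le r-k-3$, let $\bar Q_j$ consist of $Q_j$ and the split probes that have a neighbor in $Q_j$. In $H$, each added probe contributes $d-(d+1)=-1$ to $\df$. In $J$, its new edges contribute at most $-1$, and at most $-2$ if $N(z)\subseteq Q_j$. By \eqref{eq:flowQ} and Lemma~\ref{lem:linear},
\[
\df_J(Q_j)\le\df_H(\bar Q_j)-|\{z\in P:N(z)\subseteq Q_j\}|\le-\alpha\kappa y_j+\eta N .
\]
Since $\df_J(Q)\ge\df_J(Q\setminus Q_j)$, at least $-\df_J(Q_j)$ edges join $Q_j$ to $Q\setminus Q_j$. By (R1),
\begin{equation}\label{eq:growth}
\alpha\kappa y_j\le2\kappa^{-1}(y_{j+2}-y_j)+\eta N .
\end{equation}
So, above the level $\eta N$, the sequence grows by a factor $1+\alpha\kappa^2$ every two steps. As $y_r\le N|B_r(x)|$, we conclude that $y_1\le\eta N$.

The required dimension is the drop in $\mot(J)$ when $B_1(x)$ is pinned. By \eqref{eq:tree}, it is at most $\df_J(Q)-\df_J(Q\setminus Q_1)+\eta N\le dy_1+\eta N$.
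\end{proof}

We next pass from few degrees of freedom to an exact clique. The counting step is the closure argument of \cite[Section~3]{LNPR}.

\begin{lemma}\label{lem:clique}
There are constants $0<\epsilon<\nu/10$ and $r_1$ such that the following holds with probability $1-O(1/N)$. Let $P$ be any set of probes that omits at most $\epsilon N$ probes from each cell of $B_{r_1}(x)$. Add to $G[B_{r_1}(x)]$ all pairs inside $N(z)$, for $z\in P\cap B_{r_1-1}(x)$. The closure of the resulting graph has a clique that contains all but $\nu N/3$ of the vertices $a(z)$, $z\in x$.
\end{lemma}
\begin{proof}
Put $\zeta=\nu/(20(d+1))$. Apply Lemma~\ref{lem:plus} with parameters $\beta_1,\kappa_1$ for which its bound is at most $\zeta^2\nu N/100$, and let $r_1$ be the corresponding radius. Its regularity hypothesis fails with probability $O(1/N)$.

Condition on the set of probes and fix $P$. Let $z_1,\dots,z_m$ be its probes in $x$, where $\nu N/2\le m\le N$. Reveal all of $G$ except for the way in which the heads of $z_1,\dots,z_m$ are matched with their tails. This matching is uniformly random. The graph $J'$ obtained from $G[B_{r_1}(x)]$ by splitting $P\cap B_{r_1-1}(x)$ does not depend on it, and contains the graph $J$ of Lemma~\ref{lem:plus}. We may therefore assume that the motions of $J'$, restricted to the heads and tails, have dimension at most $\zeta^2m/50$.

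Reveal the matching in random order, adding the edges $a(z_i)b(z_i)$ to $J'$. Suppose that at least $\zeta m^2$ of the $m^2$ pairs $a(z_i)b(z_j)$ are unlinked. During the first $\zeta m/4$ steps, the next edge is then unlinked with probability at least $\zeta/2$, and in that case it lowers the dimension. So, except with probability $e^{-\alpha N}$, fewer than $\zeta m^2$ pairs remain unlinked at the end. Choose $\epsilon$ so small that there are at most $e^{\alpha N/2}$ sets $P$, and take a union bound.

For all but $\nu N/10$ indices $i$, the vertex $a(z_i)$ is linked to $b(z_j)$ for all but $m/(2d+2)$ indices $j$. Any $d+1$ of these vertices have more than $d(d+1)$ common neighbors in the closure. The resulting complete bipartite graph has more edges than its matrix has columns, so it contains a circuit. By Observation~\ref{obs:ext}, the $d+1$ vertices are pairwise linked.
\end{proof}

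We now fix $\epsilon$ as in Lemma~\ref{lem:clique}. We then take $\beta$ so small that any $\beta N$ vertices within distance $2$ of a regular cell have volume below $\epsilon N/2$, and take $\kappa$ small. A cell is \emph{good} if it is regular for these parameters and satisfies the conclusion of Lemma~\ref{lem:clique}.

\begin{lemma}\label{lem:minus}
If all cells of $B_{r+\ell}(x)$ are good and negative, then at most $2^{-\lfloor\ell/r_0\rfloor}N$ vertices of $x$ meet stressed edges.
\end{lemma}
\begin{proof}
The vertices that meet stressed edges have at least $4$ neighbors of the same kind. By Lemma~\ref{lem:decay}, it suffices to show that there are at most $\epsilon_1N$ of them in $x$ whenever $B_r(x)$ is good and negative. Suppose there are more. By (R1), we can choose a set $Z$ of $\lceil\kappa^5N\rceil$ of them, of degree at most $1/\kappa$, on no triangle, and at mutual distance at least $4$.

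Delete the unmarked probes from $H[B_r(x)]$, and pin $Z$ and the cells at distance $r$ from $x$. Call this graph $J_0$. Every active circuit restricts to a stress of $J_0$. Let $J$ be obtained by adding a pinned twin of each $z\in Z$, with the same neighbors. Replacing $z$ by its twin in an active circuit gives a stress of $J$ that uses this twin and no other. Therefore $\str(J)\ge\str(J_0)+|Z|$.

Let $A$ be a minimal set maximizing $\ex$ in $J$. By \eqref{eq:tree},
\begin{equation}\label{eq:twins}
|Z|\le\ex_J(A)-\ex_{J_0}(A)+\eta N\le|A\cap B_1(x)|+\eta N .
\end{equation}
Put $A_j=A\cap B_j(x)$ and $y_j=|A_j|$. Let $\bar A_j$ consist of $A_j$ and the unmarked probes $z$ with $N(z)\subseteq A_j$. By \eqref{eq:flowA} and Lemma~\ref{lem:linear}, for $j\le r-k-3$,
\[
\ex_J(A_j)\le e(\bar A_j)-d|\bar A_j|-|\bar A_j\setminus A_j|+2|Z|/\kappa\le-\alpha\kappa y_j+3\kappa^4N .
\]
Since $\ex_J(A)\ge\ex_J(A\setminus A_j)$, we obtain \eqref{eq:growth} with $4\kappa^4N$ in place of $\eta N$. Hence $y_{\lfloor r/2\rfloor}\le C\kappa^3N\le\epsilon_1N$.

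By minimality, each vertex of $A$ has at least $d+1$ neighbors that are in $A$ or pinned. Inside $B_{\lfloor r/2\rfloor}(x)$, only the neighbors of $Z$ have pinned neighbors. They have two each, and they form an independent set. Lemma~\ref{lem:decay} now gives $|A\cap B_1(x)|\le\eta N$, contradicting \eqref{eq:twins}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pure}]
If $x$ lies in no contour, then all cells of $B_\rho(x)$ are good and have the same sign. Part (i) is Lemma~\ref{lem:minus} with $\ell=\rho-r$. For part (ii), apply Lemma~\ref{lem:clique} to the marked probes. By Observation~\ref{obs:ext}, the added pairs are linked in $G$. By (R2), the cliques of adjacent cells have at least $\nu N/3$ common vertices.
\end{proof}

\section{Proof of Proposition~\ref{prop:cost}}\label{sec:cost}

For a finite set $U$ of cells, let $\str(U)=\str(H[U])$, and let $\mot_0(U)$ be the dimension of the space of motions of $H$ supported in $U$. We first compare these two functions with additive ones whose fluctuations are small. We use Edmonds' greedy rule \cite{Edmonds} for a random hierarchical order of the cells, and a dyadic decomposition as in optimal matching \cite{AKT}. This is the only place where we use $D\ge3$. In the next lemma and its application to heavy sets, constants may depend on $\kappa$ and $t$.

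\begin{lemma}\label{lem:cal}
There are nonnegative stationary fields $f$, $f'$ and $Y_0,Y_1,\dots$, determined by $G$, with the following properties.
\begin{enumerate}[(i)]
\item For every finite $U$, we have $\mot_0(U)\le\sum_Uf'$, and $\sum_Uf$ is at most $\str(U)$ plus the number of stressed edges leaving $U$.
\item The field $q(x)=\sum_{v\in x\cap H}(\inn(v)-d)+f'(x)-f(x)$ satisfies
\[\Big|\sum_\Lambda q\Big|\le\sum_{\partial\Lambda}\sum_mY_m\qquad\text{for every finite }\Lambda .\]
\item $Y_m(x)$ depends only on $G$ within distance $C2^m$ of $x$. It is at most $C4^mN^2$, and $\|Y_m(x)\|_p\le C_pN^{1-1/(2D)}2^{-m/5}$ for every $p\ge2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\xi$ be a uniformly random vector of $2$-adic integers. It defines nested partitions of $\Z^D$ into \emph{dyadic cubes}, those of side $2^j$ having corners congruent to $\xi$ modulo $2^j$. The \emph{level} of $x$ is the largest $k$ such that $2^k$ divides some $x_i-\xi_i$. Order the cells by level. Within a level, compare two cells by the lexicographic order of the children of the smallest dyadic cube containing both. Order the columns of the rigidity matrix of $H$ by their cells and the edges by their later cells, breaking ties arbitrarily.

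Let $f^\xi(x)$ count the edges with later cell $x$ that are last in the support of some stress. Let $f'^\xi(x)$ count the columns in $x$ that are last in the support of some finitely supported motion. By Gaussian elimination, $\sum_Uf^\xi$ is at least $\str(U)$, and at most the dimension of the stresses restricted to the edges meeting $U$. Similarly, $\sum_Uf'^\xi$ is at least $\mot_0(U)$, and at most the dimension of the motions restricted to $U$.

Let $f,f'$ be the averages over $\xi$. Then (i) holds. On a large box, these bounds and the rank-nullity theorem show that $\sum q$ is a boundary term. Hence $\E q=0$.

Fix $\xi$ and put $s=2^k$. Let $q_k$ be the restriction of $f'^\xi-f^\xi$ to the cells of level $k$, minus its expectation over $G$. For $k=0$, add to it the centered field $\sum_{v\in x\cap H}(\inn(v)-d)$ on all cells. Since $\E q=0$, the field $q$ is the average of $\sum_kq_k$ over $\xi$.

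The cells of level above $k$ form walls that cut $\Z^D$ into boxes of side $2s-1$. A stress or motion supported off these walls splits among the boxes. Within a box, the level-$k$ cells of a dyadic cube form an interval in our order. So the sums of $f^\xi$ and $f'^\xi$ over these cells are differences of two values of $\str$ and of $\mot_0$. Such values change by a bounded amount when an edge or a vertex of $H$ changes. For a dyadic cube $Q$ of side $w$, \eqref{eq:conc} therefore shows that $q_k(Q)=\sum_Qq_k$ satisfies
\begin{equation}\label{eq:cube}
\|q_k(Q)\|_p\le C_p\sqrt N\max(s,w)^{D/2}.
\end{equation}
If $w<s$, then $Q$ has $O(w^{D-1})$ cells of level $k$, so also $\|q_k(Q)\|_p\le C_pNw^{D-1}$.

Let $\lambda_Q=|\Lambda\cap Q|/|Q|$. By \eqref{eq:cube}, almost surely $\lambda_Qq_k(Q)\to0$ as $Q$ grows. Telescoping gives
\[
\sum_\Lambda q_k=\sum_Q\ \sum_{Q'\text{ a child of }Q}(\lambda_{Q'}-\lambda_Q)\,q_k(Q').
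\]
If $Q$ has side $2w$, the isoperimetric inequality in a cube gives $|\lambda_{Q'}-\lambda_Q|\le Cw^{1-D}|\partial\Lambda\cap Q|$. For $w=2^j$, let $Y_{j,k}(x)$ be the average over $\xi$ of $Cw^{1-D}\sum_{Q'}|q_k(Q')|$, where $Q$ is the dyadic cube of side $2w$ containing $x$. Put $Y_m=\sum_{\max(j,k)=m}Y_{j,k}$. Then (ii) holds, and so do the first two claims of (iii).

If $w\ge s$, then \eqref{eq:cube} gives $\|Y_{j,k}\|_p\le C_p\sqrt Nw^{1-D/2}\le C_p\sqrt{N/w}$. If $w<s$, then $Q$ contains a cell of level $k$ only for a fraction $O(w/s)$ of the vectors $\xi$. Hence
\[
\|Y_{j,k}\|_p\le C_p\min\big(Nw/s,\ \sqrt Ns^{D/2-1}w^{2-D}\big)\le C_pN^{1-\frac1{2(D-1)}}s^{-\frac{D-2}{2(D-1)}} .
\]
The last step takes the geometric mean with weights $\frac{D-2}{D-1}$ and $\frac1{D-1}$. Since $\frac{D-2}{2(D-1)}\ge\frac14$, part (iii) follows.
\end{proof}

Define
\[
Y(x)=\sum_mY_m(x)+C\,(N+\vol(x))\,\mathbf 1[x\text{ is not good}],
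\]
where goodness refers to the first setting. Clearly $\|Y(0)\|_2\le CN$.

\begin{proof}[Proof of Proposition~\ref{prop:cost}(i)]
We use the usual count for greedy lattice animals \cite{CGGK}. Suppose that cells are \emph{flagged} with probability $\pi$, independently at distances above $s$. Let $K\ni0$ be a connected set of $n$ cells, at least $\zeta n$ of them flagged. Then $K$ contains $j=\lceil\zeta n/(3s)^D\rceil$ flagged cells at mutual distance above $s$. They are visited by a walk of length $2n$ from $0$, so there are at most $(Cn/j)^{Dj}$ choices for them. Thus such a $K$ exists with probability at most
\begin{equation}\label{eq:animal}
\big(C(s^D/\zeta)^D\pi\big)^j .
\end{equation}

First flag the cells with $Y_m>N^{1-2\gamma}2^{-m/10}$, and take $\zeta=N^{-2}8^{-m}$. By Lemma~\ref{lem:cal}(iii), $\pi\le C_A(N2^m)^{-A}$ for every $A$. As $n\le(N2^m)^Cj$, the bound \eqref{eq:animal} is at most $(N2^m)^{-1}n^{-11D}$. The same argument applies, with $m=0$, to the cells of volume above $CN$.

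Next flag the cells that are not good, and take $\zeta=N^{-2\gamma}$. Now $s=O(1)$, $\pi=O(1/N)$ and $n\le CN^{2\gamma}j$. So \eqref{eq:animal} is at most $CN^{-1/2}n^{-11D}$.

If none of these events occurs, then $\sum_KY\le CN^{1-2\gamma}n$, and $K$ is not heavy. Sum over $m$ and $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cost}(ii) and (iii)]
We first treat a finite system. Let $\Gamma_0$ be the set of singular cells in $\Gamma$, and let $W\subseteq\Gamma$ be its $3r$-neighborhood. Put
\[
\Lambda=\{\sigma'=1\}\setminus W,\qquad U=W\cup\Lambda .
\]
The function $\sigma'$ changes only between cells of $\Gamma_0$. Hence $\partial\Lambda\subseteq W$, and for $x\in\partial\Lambda$ the ball $B_{2r}(x)$ lies in $U$ and is good and positive. Similarly, if $x\in U$ is adjacent to a cell outside $U$, then $x\in W$ and $B_{2r}(x)$ is good and negative. We write $\Err$ for any quantity bounded by
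\[
\eta N|\Gamma_0|+C\sum_{x\in\Gamma_0\text{ not good}}(N+\vol(x))+O_N(1),
\]
where the last term accounts for the cells near $u$ and $v$. In this proof $\alpha$ does not depend on $\kappa$.

By Lemma~\ref{lem:minus} and (R1), at most $\Err$ stressed edges leave $U$. So Lemma~\ref{lem:cal}(i) gives
\begin{equation}\label{eq:lower}
\sum_\Lambda f\le\sum_Uf\le\str(U)+\Err .
\end{equation}

We now bound $\str(U)$ from above. Let $P_+$ and $P_-$ be the marked and the unmarked probes within distance $1$ of a good cell of $\Gamma_0$. Deleting $P_-$ from $H[U]$ destroys no stress. Let $H'$ be the resulting graph and $V_U=V(H)\cap U$. Then
\[
\str(U)=\mot(H')+e(V_U)-d|V_U|-|P_-| .
\]

Let $M$ consist of the motions of $H'$ whose extension by zero satisfies the equation of every stressed edge. This subspace has codimension at most $\Err$. By Observation~\ref{obs:ext}, its members satisfy \eqref{eq:motion} for all pairs inside $N(z)$, whenever $z$ is a marked probe other than $u,v$ with $N(z)\subseteq U$. Their value at such a probe is determined by their values on $N(z)$. By Lemma~\ref{lem:plus}, requiring them to vanish on $\partial\Lambda$ costs at most $\eta N$ dimensions per cell.

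A motion in $M$ that vanishes on $\partial\Lambda$ is the sum of its restrictions to $\Lambda$ and to $W\setminus\partial\Lambda$. The first is a motion of $H$. The second determines, and is determined by, a motion of the graph $J$ obtained from $H'[W]$ by splitting $P_+$ and pinning $\partial\Lambda$. By \eqref{eq:tree}, some set $Q$ of unpinned vertices of $J$ satisfies
\[
\mot(H')\le\mot_0(\Lambda)+\df_J(Q)+\Err .
\]

Let $\bar Q$ consist of $Q$ and the probes of $P_+\cup P_-$ that have a neighbor in $Q$. Put $A=V_U\setminus\bar Q$ and
\[
\Pi=|\{z\in P_-:N(z)\subseteq A\}|+|\{z\in P_+:N(z)\cap A=\emptyset\}| .
\]
Counting as in Lemma~\ref{lem:plus}, we find $\df_J(Q)-|P_-|\le\df_{H[U]}(\bar Q)-\Pi$. Moreover, $\df_{H[U]}(\bar Q)+e(V_U)-d|V_U|=e(A)-d|A|$. Since $A$ contains all vertices of $H$ in $\Lambda$, \eqref{eq:flowA} and (R1) give
\begin{equation}\label{eq:upper}
\str(U)\le\mot_0(\Lambda)+\sum_{v\in\Lambda\cap H}(\inn(v)-d)-\kappa\cut(A)-\Pi+\Err .
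\end{equation}

Let $x\in\Gamma_0$ be good. Since $x$ is singular, $B_1(x)$ contains more than $\epsilon N$ marked probes and more than $\epsilon N$ unmarked ones. By (R4), either $\beta'N$ edges of $B_k(x)$ are cut, or one of $A$ and $V(H)\setminus A$ has fewer than $\beta N$ vertices in $B_2(x)$. In the latter case, fewer than $\epsilon N/2$ probes have a neighbor among these vertices. So at least $\epsilon N/2$ probes of $B_1(x)$ are counted by $\Pi$. Summing over $x$,
\[
\kappa\cut(A)+\Pi\ge\alpha\kappa N|\Gamma_0|-\Err .
\]
Combining this with \eqref{eq:lower}, \eqref{eq:upper} and Lemma~\ref{lem:cal}, we obtain
\[
\alpha\kappa N|\Gamma_0|\le\sum_\Lambda q+\Err\le\sum_\Gamma Y+\eta N|\Gamma_0|+O_N(1).
\]
For small $\kappa$ we have $\eta\le\alpha\kappa/2$. As $|\Gamma|\le(3\rho)^D|\Gamma_0|$, part (ii) follows.

For part (iii), repeat the argument with $U$, $W$ and $\Lambda$ intersected with a large box $\Omega$. Pin the outer layer of $\Omega$ together with $\partial\Lambda$. In the cells within distance $5r$ of $\partial\Omega$, leave the probes unchanged and replace each estimate by the trivial bound $C(N+\vol(x)+Y(x))$. This adds an error of expectation $O_N(|\partial\Omega|)$. Take expectations, divide by $|\Omega|$, and let $\Omega$ grow.
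\end{proof}

\section{Open Problems}\label{sec:open}

Our lower bound on the jump comes from the neighbors of probes only. We expect the true jump to approach the mean-field value, which is the density of the giant clique found in \cite{Peled}.

\begin{conj}
For $d,D\ge3$, the limit of $\theta(c)$ as $c\downarrow c_*(N)$ tends to $\phi(c_d)$ as $N\to\infty$.
\end{conj}

The proof leaves open the value of $\theta$ at $c_*$ itself. We expect that $\theta(c_*)=0$, and that an infinite pinned cluster is already present at $c_*$ when the vertices outside a large box are pinned.

One may also ask about infinite rigid subgraphs in place of rigid clusters. For $d\ge3$, a pair of vertices in a cluster can be linked through a flexible piece that lies outside the cluster, and on a lattice such pieces occur with positive density. It is therefore plausible that infinite rigid subgraphs have a strictly larger threshold, with a jump of its own.

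Finally, the simulations in \cite{CT} concern the nearest-neighbor face-centred cubic lattice. Lemma~\ref{lem:cal} does not use the tree-like structure of $G$, but our lower bound on the cost of an interface does. Proving such a bound for a nearest-neighbor lattice appears to require a different idea.

\end{document}
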